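# Nonuniqueness of weak solutions of the Vlasov–Maxwell system, with the sharp Sobolev threshold

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We consider the relativistic Vlasov–Maxwell system in three dimensions:

$$
\begin{gathered}
\partial_t f+v(p)\cdot\nabla_x f+(E+v(p)\times B)\cdot\nabla_p f=0,\qquad v(p)=p/\sqrt{1+|p|^2},\\
\partial_tE=\operatorname{curl}B-j,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}E=\rho,\quad \operatorname{div}B=0,
\end{gathered}
$$

where $(\rho,j)=\int(1,v)f\,dp$. Write $F=(E,B)$ and $\mathcal L(F,w)=E+w\times B$.

A *weak solution* has $0\le f\in L^\infty_t(L^1\cap L^\infty)$ and bounded energy $\iint\sqrt{1+|p|^2}f+\frac12\int|F|^2$, and solves the Cauchy problem in distributions. It is *compactly supported* if $f$ has compact support in $(t,x,p)$.

**Previous results.** DiPerna and Lions [DL] proved in 1989 that global weak solutions exist for all finite-energy data with $0\le f_0\in L^1\cap L^\infty$ satisfying the divergence constraints. See Rein [R] for the relativistic case. Whether these solutions are unique has remained open.

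Classical solutions are unique and persist while the momenta stay bounded [GS]. A recent preprint proves global existence for smooth data [O]. Jabin and Masmoudi [JM] constructed a unique particle flow in a given rough vacuum field. The roughest uniqueness theory I know for the coupled system is due to Cheverry and Ibrahim [CI, Corollary 12], who obtain unique local "strong-weak" solutions in the framework $L^\infty\times H^1\times H^1$.

For Vlasov–Poisson, Huang, Wu and Xiong [HWX] recently proved nonuniqueness using unbounded velocities. That feature is necessary there, because solutions with bounded $\rho$ are unique [L].

**New result.** We answer the uniqueness question for Vlasov–Maxwell in the negative, even for small data, bounded densities and bounded momenta.

**Theorem 1.** *Let $0<\alpha<1$. There are data $0\le f_0\in C_c^\alpha(\mathbb R^6)$ and $F_0\in H^\alpha(\mathbb R^3)$, arbitrarily small in these norms, with two compactly supported weak solutions $(f^\pm,F^\pm)$ on $[0,1]$ such that:*

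- *$f^+$ and $f^-$ do not coincide on any interval $[0,t]$, $t>0$;*
- *$f^\pm$ are continuous and $F^\pm\in C([0,1];H^\alpha)$;*
- *both solutions are transported by characteristics and conserve the energy and all $L^p$ norms of $f$.*

*Both extend to global weak solutions. The same holds for the nonrelativistic system, $v(p)=p$.*

The exponent cannot be improved.

**Theorem 2.** *If $f_0$ is bounded and compactly supported and $F_0\in H^1$, the relativistic system has at most one compactly supported weak solution on any interval $[0,\bar T]$.*

Theorem 1 is the main contribution. Theorem 2 is at the regularity level already identified in [CI]. I include a direct proof so that sharpness holds within one solution class.

**Method.** Friesen, Rüdiger and Sundar [FRS] compare two solutions of the Enskog equation through a coupling, measured in shifted coordinates that exactly compensate free transport. Our proof of Theorem 2 uses an analogous shift.

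For Theorem 2, a wave is a superposition of free transports. We compare coupled particles at equal phase $t-\omega\cdot x$, so the wave is never differentiated.

For Theorem 1, the coupling itself is the unknown of a fixed-point problem, and we bound a displacement from *below*. Infinitely many small packets are placed near the origin. A discrepancy in packet $k+1$ displaces packet $k$ slightly. A train of light pulses then subjects packet $k$ to $n$ steps of Chirikov's standard map [C], which amplifies the displacement. The gain grows with $n$, while the exponents of all losses do not.

A cascade of packets communicating through dipole fields, with data selected by a fixed point, also appears in [HWX]. Their amplifier consists of fast particle beams.

Throughout, $\delta g=g^+-g^-$. Put $\ell(h)=h(1+\log_+(1/h))$, and let $\|g\|_{LL}$ be the sup norm of $g$ plus its best constant for the modulus of continuity $\ell$. The letter $\chi$ denotes fixed smooth cutoffs with values in $[0,1]$, equal to $1$ on the ball of radius $1/4$ and supported in the open ball of radius $1/2$.

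## 2. Retarded fields

Let $Y$ be a path with speed bounded away from $1$, in uniform motion in the distant past. Its retarded time $s=s(t,x)$ is defined by $t-s=|x-Y(s)|=:R$. Put $\nu=(x-Y(s))/R$. Then $R\asymp|x-Y(t)|$. The retarded potentials

$$
\int\frac{\delta_0(t-s-|x-Y(s)|)}{4\pi|x-Y(s)|}\,(1,\dot Y(s))\,ds \tag{2.1}
$$

give the classical Liénard–Wiechert field

$$
F[Y](t,x)=\frac{c_0(\nu,\dot Y(s))}{R^2}+\frac{c_1(\nu,\dot Y(s))\ddot Y(s)}{R},\tag{2.2}
$$

with $c_0,c_1$ smooth. It solves Maxwell's equations for a unit charge moving along $Y$.

Call $Y$ *$\Lambda$-regular*, $\Lambda\ge1$, if $|\dot Y|\le1/2$ and $\|\ddot Y\|_{LL}\le\Lambda$. Suppose two such paths satisfy $|\delta Y|+|\delta\dot Y|\le h$ and $|\delta\ddot Y|\le h'$ up to time $t$. Their retarded times and retarded positions differ by at most $2h$. Their retarded velocities differ by at most $3\Lambda h$, and their retarded accelerations by at most $h'+2\Lambda\ell(h)$. Hence, if $d=|x-Y^+(t)|\ge10h$,

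$$
|F[Y^+]-F[Y^-]|(t,x)\lesssim\Lambda^2\Big(\frac{\ell(h)+h'}d+\frac h{d^2}+\frac h{d^3}\Big).\tag{2.3}
$$

**Lemma 3.** *Let $\pi$ be a measure on pairs of $\Lambda$-regular paths with $|Y^\pm(0)|\le1$ and $\ddot Y^\pm=0$ before time $-1$. Suppose the laws of $Y^\pm(t)$ have densities at most $\varrho$ for $t\in[0,1]$. Then $\mathcal F^\pm=\int F[Y^\pm]\,d\pi$ satisfy*

$$
\|\mathcal F^\pm\|_{LL([0,1]\times\mathbb R^3)}+\|\mathcal F^\pm\|_{C([0,1];H^\alpha)}\lesssim\varrho\Lambda^3 .
$$

*If $|\delta Y|+|\delta\dot Y|\le h$ up to time $t$, then $|\delta\mathcal F(t,\cdot)|\lesssim\varrho\Lambda^3h^{1/3}$.*

*Proof.* By (2.2), $|\mathcal F^\pm|\lesssim\varrho\Lambda$, so only $h\le1$ matters. Paths with $d\le10h$ contribute $O(\varrho\Lambda h)$ to each field. Integrating (2.3) over the others gives $O(\varrho\Lambda^2(\ell(h)+h'))$.

Applying this to a path and its space or time translate gives the $LL$ bound. For the last assertion, interpolation over a backward time interval of length $h^{2/3}$ gives $h'\lesssim\Lambda h^{1/3}$.

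For $|x|\ge10$ the retarded times are less than $-1$, so $|\mathcal F^\pm|+|\nabla\mathcal F^\pm|\lesssim\varrho|x|^{-2}$. Together with the $LL$ bound, this gives boundedness in every $H^\alpha$, $\alpha<1$, and continuity in $L^2$. Interpolation gives continuity in $H^\alpha$. ∎

## 3. A light pulse

**Lemma 4.** *For large $K$ and $L=K^3$ there is a smooth real vector field $\mathcal A(\theta,y)$, with $(\partial_\theta^2-\Delta)\mathcal A=0$ and $\operatorname{div}\mathcal A=0$, satisfying the following bounds uniformly in $K$.*

1. *$|\partial^\gamma\mathcal A|\lesssim1$ and $\|\nabla_{\theta,y}\mathcal A(\theta)\|_{H^1}\lesssim K^{7/2}$.*
2. *Fix $c>0$ and $M$. If $|y-\theta\omega|\ge c(|\theta|+|y|)$ for all unit vectors $\omega$ with $|\omega_1|\le2/3$, then*
$$|\partial^\gamma\mathcal A(\theta,y)|\lesssim\big(L/(|\theta|+|y|)\big)^M.$$
*In particular, this holds when $|y|\le|\theta|/2$.*
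3. *$\int\sup_{|y|\le K^2}|\partial^\gamma\mathcal A|^2d\theta\lesssim K$, and in $C^2(\{|y|\le K^2\})$,*
$$V(y):=\frac12\int_{-K^4}^{K^4}|\mathcal A|^2d\theta=K(1+\cos y_1)+O(1).$$

*Proof.* Let $\xi_\pm=(\pm\frac12,\frac{\sqrt3}2,0)$, and let $P_\xi$ be the orthogonal projection onto $\xi^\perp$. Take $\chi$ radial, and set $g(u)=\int e^{-iu\zeta_1}\chi(\zeta)d\zeta$ and $\lambda^2=2K/(L\int g^2)$. Define $\mathcal A=\lambda\operatorname{Re}\mathcal W$, where

$$
\mathcal W=\sum_\pm\int\Big[e^{i(\xi\cdot y-|\xi|\theta)}P_\xi e_3\Big]_{\xi=\xi_\pm+\zeta/L}\chi(\zeta)\,d\zeta .
$$

The equations and the pointwise bound in (1) are immediate. By Plancherel, the Sobolev norm is $O(\lambda L^{3/2})=O(K^{7/2})$.

The $\zeta$-gradient of the phase is $(y-\theta\xi/|\xi|)/L$, and its higher derivatives are $O(|\theta|/L^2)$. Repeated integration by parts gives (2).

For (3), write

$$\mathcal W=\sum_\pm e^{i(\xi_\pm\cdot y-\theta)}w_\pm(\theta/L,y/L,1/L).$$

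The function $(|\xi_\pm+h\zeta|-1)/h$ is smooth up to $h=0$, and its $\zeta$-gradient has length one. Thus $w_\pm(u,Y,h)$ is smooth and Schwartz in $u$, uniformly for $|Y|\le1$ and small $h\ge0$. This gives the first bound, since $\lambda^2L\asymp K$.

Also $w_\pm(u,0,0)=g(u)e_3$. In $2|\operatorname{Re}\mathcal W|^2=|\mathcal W|^2+\operatorname{Re}(\mathcal W\cdot\mathcal W)$, the last term carries the factor $e^{-2i\theta}$. Its integral, and the tails $|\theta|>K^4$, are $O(K^{-M})$ for every $M$. Therefore

$$V=\tfrac12\lambda^2L\Big[(1+\cos y_1)\int g^2+O\big((1+|y|)/L\big)\Big],$$

and the expansion can be differentiated twice in $y$. ∎

## 4. The amplifier

Fix integers $m\ge20$ and $n$. Constants may depend on them, and $K$ is large. Set

$$T=K^{-1},\qquad\tau=K^{-2},\qquad\eta=K^{-m},\qquad r=\eta^2\tau .$$

Given a centre $z$, use the variables $\sigma=(t-T)/\tau$ and $y=(x-z)/r$. Define

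$$
A(t,x)=\eta\,a(\sigma,y),\qquad a(\sigma,y)=\sum_{i=0}^{n-1}\mathcal A\Big(\frac{\sigma-i}{\eta^2}-K^4,\,y\Big).
$$

The *pump* $\mathcal P=(-\partial_tA,\operatorname{curl}A)$ solves the vacuum Maxwell equations. By scaling,

$$
\|\mathcal P(t)\|_{H^\alpha}\lesssim\eta\,r^{1/2-\alpha}K^{7/2}\le K^{-2m(1-\alpha)+9/2}.\tag{4.1}
$$

Consider a particle $(X,p)$ driven by $\mathcal P$ and an additional force $\Phi(t)$. Put $Q=(p+A)/\eta^2$ and $\phi=\tau\eta^{-2}\Phi$. Since $\frac d{dt}(p+A)=\sum_l\dot X_l\nabla A_l+\Phi$, we have

$$
\frac{dy}{d\sigma}=\eta^{-2}v(\eta^2Q-\eta a),\qquad
\frac{dQ}{d\sigma}=\eta^{-3}\sum_l v_l(\eta^2Q-\eta a)\nabla a_l+\phi .
$$

Below, $y_i,Q_i$ denote the values at $\sigma=i$, and $\psi_i=y_i\cdot e_1$.

**Lemma 5.** *Suppose $|y_0|\le2$, $|Q_0|\le1$ and $|\phi|\le1$. Then $|y|+|Q|\lesssim K$ on $[0,n]$, and*

$$
Q_{i+1}=Q_i+K\sin\psi_i\,e_1+O(1),\qquad y_{i+1}=y_i+Q_{i+1}+O(1).\tag{4.2}
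$$

*For two such motions, put $D=|\delta y|+|\delta Q|$, $D_i=D(i)$ and $g_i=\sup_{[i,i+1]}|\delta\phi|$. Then both $\delta y_{i+1}$ and $\delta Q_{i+1}$ equal*

$$
K\,\delta(\sin\psi_i)\,e_1+O(D_i+g_i),\tag{4.3}
$$

*and*

$$
\sup_{[i,i+1]}D+\int_i^{i+1}\Big|\frac{d\,\delta y}{d\sigma}\Big|d\sigma\lesssim K(D_i+g_i).\tag{4.4}
$$

*Proof.* We work in the region $|y|,|Q|\le K^2$. The estimates show that the motion never leaves it.

In the window $i\le\sigma\le i+2\eta^2K^4$, use the time $\theta=(\sigma-i)/\eta^2-K^4$. The other pulses are $O(K^{-M})$ there. Since $v(p)=p+O(|p|^3)$,

$$
\frac{dy}{d\theta}=O(\eta),\qquad\frac{dQ}{d\theta}=-\tfrac12\nabla|\mathcal A|^2+O(\eta K^2)+\eta^2\phi .
$$

The $O$-terms are functions of $(\theta,y,Q)$ whose first $(y,Q)$-derivatives obey the same bounds.

By Lemma 4(3), across the window $y$ changes by $O(\eta K^4)$, and $Q$ changes by $-\nabla V(y_i)+O(\eta K^6)$. Within the window, $Q$ changes by $O(K)$. For differences, with suprema over the window,

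$$
\int\Big|\frac{d\,\delta y}{d\theta}\Big|d\theta\lesssim\eta K^4\sup D,\qquad
|\delta Q-\delta Q_i|\lesssim K\sup|\delta y|+\eta K^6\sup D+g_i .
$$

Hence $\sup D\lesssim K(D_i+g_i)$. Now freeze $y^\pm$ at $y_i^\pm$ in $\nabla|\mathcal A|^2$, using Lemma 4(3) for the second and third derivatives. The total change of $\delta Q$ is

$$-\delta\big(\nabla V(y_i)\big)+O\big(\eta K^7(D_i+g_i)\big).$$

On the rest of $[i,i+1]$, Lemma 4(2) gives $dy/d\sigma=Q+O(\eta^4K^6)$ and $dQ/d\sigma=\phi+O(K^{-M})$, again with first derivatives. Compose the two stages and insert the expansion of $V$. ∎

## 5. Admissible couplings and their fields

### Parameters

Choose, in this order:

- a small absolute constant $\kappa>0$;
- $m\ge20$ with $m(1-\alpha)\ge3$;
- $q\in(1,5/4]$ with $q\alpha<1$;
- a large integer $n$, and $N=(n+2m+3)/q$;
- a large number $K_1$, and $K_{k+1}=K_k^q$.

Implicit constants may depend on $\alpha,\kappa,m,q,n$, but never on $k$ or $K_1$. The letter $b$ denotes an exponent that may increase from line to line and **depends only on $m$**. We take $n$ so large that $N$ dominates the finitely many such exponents that occur.

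Define $T_k,\tau_k,\eta_k,r_k,\mathcal P_k$ as in Section 4, with $K=K_k$ and centre $z_k=\kappa T_ke_1$. Put $K_0=K_1$, $T_0=T_1$, and

$$\vartheta_k=K_k^{-30m},\qquad w_k=K_k^{-2m-1},\qquad\varepsilon_k=K_k^{-N}.$$

The ratio $T_{k+1}/T_k$ is uniformly small, and the choice of $N$ gives

$$\varepsilon_{k+1}/r_k=K_k^{-n-1}.\tag{5.1}$$

When $k$ is fixed, we drop it from $K,T,\tau,\eta,r,\vartheta,w$.

### Couplings

Let $\Gamma_k$ be the set of pairs $X^\pm\in C^2([0,1];\mathbb R^3)$ with the following properties.

**(A1)** The two paths have the same position, velocity and acceleration at $t=0$. Moreover,

$$|X^\pm(0)-z_k|\le r,\quad|\dot X^\pm|\le\kappa^2,\quad|\ddot X^\pm(0)|\le\kappa^2,\quad\|\ddot X^\pm\|_{LL}\le r^{-2}.$$

**(A2)** For $0\le i\le n$, we have $|\delta X|+|\delta\dot X|\le K^{9m+i}\varepsilon_{k+1}$ on $[0,T+i\tau]$.

**(A3)** The number $u=\delta\dot X(2T)\cdot e_1$ lies in $[w/K,Kw]$, and $\int_0^{2T}|\delta\dot X|\le2uT$. On $[2T,2T_{k-1}]$,

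$$|\delta\dot X-ue_1|\le K^{-1/2}u,\qquad|\ddot X^\pm|\le u.$$

The set $\Gamma_k$ is compact in $C^2\times C^2$. Let $\mathcal M_k$ consist of the nonnegative measures $\pi_k$ on $\Gamma_k$ such that

$$
\int u\,d\pi_k=\varepsilon_k,\qquad\text{and the laws of }X^\pm(t)\text{ have densities}\le K^{100m}\varepsilon_k\text{ for all }t.\tag{5.2}
$$

Their masses are at most $K^{2m+2}\varepsilon_k$. Thus $\mathcal M_k$ is convex and weakly compact.

It is also nonempty. Take $X^-\equiv x$ and $X^+(0)=x$, and let $\dot X^+$ increase smoothly from $0$ to $we_1$ during $[3T/2,2T]$. Distribute $x$ uniformly on $B(z_k,r)$ with mass $\varepsilon_k/w$.

Set $\mathcal M=\prod_{k\ge1}\mathcal M_k$, and fix $\pi\in\mathcal M$.

### Fields

Extend each path to $t<0$ by $X(0)+t\dot X(0)+\frac12t^2\chi(t)\ddot X(0)$. The extended paths are $Cr^{-2}$-regular, and $X^+=X^-$ for $t\le0$. Put

$$\mathcal F_k^\pm=\int F[X^\pm]\,d\pi_k .$$

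These two fields agree at $t=0$.

We next arrange that generation $k$ does not disturb the smaller generations at early times. At $t=0$, on the ball $|x|\le\kappa T/2$, both components of $\mathcal P_k+\mathcal F_k^\pm$ are divergence free, with $C^{10}$ norm at most $K^{-N+b}$. For the pump this follows from Lemma 4(2). For $\mathcal F_k^\pm$ it follows from (2.2) and the mass bound, because $R\gtrsim T$ and the retarded times are negative.

If $U$ is either component, then on this ball

$$U=\operatorname{curl}S,\qquad S(x)=-x\times\int_0^1\lambda U(\lambda x)\,d\lambda .$$

Let $\mathcal C_k$ be the vacuum solution whose initial components are $\operatorname{curl}(\chi(x/\kappa T)S)$. It does not depend on the sign $\pm$. Its $H^4$ norm, and hence its space-time $C^1$ norm, is at most $K^{-N+b}$.

Put $G_k^\pm=\mathcal F_k^\pm-\mathcal C_k$. Lemma 3 and finite speed of propagation give

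$$
\|G_k^\pm\|_{LL}+\|G_k^\pm\|_{C_tH^\alpha}\le K_k^{-N+b},\qquad
\mathcal P_k+G_k^\pm=0\ \text{ if }|x|+t\le\kappa T_k/4.\tag{5.3}
$$

Define

$$F^\pm=\sum_{k\ge1}(\mathcal P_k+G_k^\pm).$$

By (4.1) and (5.3), the series converges in $C([0,1];H^\alpha)$, with norm tending to zero as $K_1\to\infty$. Also $F^+(0)=F^-(0)$.

Generation $k$ will stay in the convex tube

$$\Omega_k=\{0\le t\le1,\ |x-z_k|\le\kappa^2(t+T_k)\}.$$

The other pumps miss this tube. To see this, let $j\ne k$, $T_*=\max(T_j,T_k)$ and $(t,x)\in\Omega_k$. Let $h$ be $t$ minus the central time of a pulse of $\mathcal P_j$. For unit $\omega$ with $|\omega_1|\le2/3$,

$$
|x-z_j-h\omega|\ge\tfrac13\big(\kappa T_*/2+|h|\big)-\kappa^2(|h|+3T_*)\ge\tfrac\kappa{10}(T_*+|h|).
$$

Lemma 4(2) therefore gives $\|\mathcal P_j\|_{C^1(\Omega_k)}\le K_j^{-N}$. Write $F^\pm=\mathcal P_k+H^\pm$ on $\Omega_k$. By (5.3),

$$
\|H^\pm\|_{LL(\Omega_k)}\le K_1^{-N+b},\qquad
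\|H^\pm\|_{LL(\Omega_k\cap\{t\le2T_j\})}\le K_j^{-N+b}\quad(j=k-1,k).\tag{5.4}
$$

The second bound holds because all generations with index less than $j$ vanish on that set.

### The signal from generation $k+1$

For a slow particle, the shifted difference $\delta X+(T-t)\delta p$ is constant under free motion, to leading order. A force changes it at the rate $(T-t)\delta\dot p$. Part (c) below bounds the resulting increment from below.

**Lemma 6.** *Fix $k$. Put $\varepsilon=\varepsilon_{k+1}$ and $\mathcal S=\delta\mathcal F_{k+1}$, with electric part $\mathcal S_E$. Let $0\le t\le2T$ and $x,x'\in B(z_k,\kappa^2T)$.*

*(a) $|\mathcal S(t,x)|\le K^{8m}\varepsilon$. If $|x-x'|\le\vartheta$, then $|\mathcal S(t,x)-\mathcal S(t,x')|\le\varepsilon$.*

*(b) If $t\ge T/2$, then $|\mathcal S(t,x)|\lesssim\varepsilon T^{-2}$.*

*(c) The function $I(t)=\int_0^t(t-t')\mathcal S_E(t',x)\,dt'$ satisfies*

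$$I(T)\cdot e_1\asymp|I(T)|\asymp\varepsilon,\qquad|I'(T)|\lesssim\varepsilon/T.$$

*Proof.* Let $Y^\pm$ be a pair in $\Gamma_{k+1}$. For $0\le s\le2T$, (A1) and (A3) give

$$
x-Y^\pm(s)=\kappa T(e_1+O(\kappa)),\qquad\delta Y(s)=u\,(se_1+o(T)),\qquad\int_0^T|\delta\dot Y|\le3uT.\tag{5.5}
$$

In this proof $O(\cdot)$ has absolute constants, and $o(\cdot)$ refers to $K_1\to\infty$.

(a) The mass of $\pi_{k+1}$ is at most $K^{5(m+1)/2}\varepsilon$, and its paths are $\Lambda$-regular with $\Lambda\lesssim K^{5(m+1)}$. By (2.2) and (2.3), the two quantities are at most a constant times the mass, multiplied by $\Lambda K^2$ and by $\Lambda^2K^3\vartheta^{1/2}$ respectively. Now use $m\ge20$.

(b) The retarded times lie in $[T/4,2T]$. There $|\delta Y|\lesssim uT$, $|\delta\dot Y|\lesssim u$ and $|\ddot Y^\pm|\le u$. Hence (2.2) gives $|\delta F[Y]|\lesssim uT^{-2}$. Integrate using (5.2).

(c) Insert the potentials (2.1) and integrate the time derivative of the vector potential by parts. The paths coincide for $s\le0$. So, for $T/2\le t\le T$, the contribution of one pair to $I(t)$ is

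$$
\frac1{4\pi}\,\delta\int_0^{s(t,x)}\Big[(t-s)\frac{x-Y(s)}{|x-Y(s)|^3}-\frac{\dot Y(s)}{|x-Y(s)|}\Big]ds.\tag{5.6}
$$

The two upper limits differ by $O(uT)$, and between them the integrand is $O(1/(\kappa T))$. This contributes $O(u/\kappa)$. By (5.5), the second term of the integrand also contributes $O(u/\kappa)$.

The derivative of $(x-Y)/|x-Y|^3$ with respect to $Y$ is $(3\nu\otimes\nu-\mathrm{Id})/R^3$. Thus the first term contributes $O(u/\kappa^3)$. At $t=T$, apart from the factor $1/4\pi$, it contributes

$$
\frac{2u}{(\kappa T)^3}\int_0^T(T-s)s\,ds\;(e_1+O(\kappa))=\frac u{3\kappa^3}(e_1+O(\kappa)).
$$

This dominates the other terms when $\kappa$ is small. Integration against $\pi_{k+1}$ proves the first assertion, and also gives $|I|\lesssim\varepsilon$ on $[T/2,T]$. Since $|I''|\lesssim\varepsilon T^{-2}$ there by (b), the bound on $I'(T)$ follows. ∎

## 6. Proof of Theorem 1

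Fix $\pi\in\mathcal M$ and $k$. Write $\varepsilon=\varepsilon_{k+1}$ and $t_*=T+n\tau<3T/2$. We construct a new measure $\pi_k'\in\mathcal M_k$ from the characteristics of $F^\pm$ that start in

$$\mathcal Z_k=\{(x,p):|x-z_k|\le r,\ |p|\le\vartheta\}.$$

### Step 1. The characteristics

The fields are log-Lipschitz on $\Omega_k$. Hence the characteristics are unique, depend continuously on their initial points, and preserve volume, as long as they stay in the tube. We follow them through three periods, using (5.4).

- On $[0,T]$, the pump and its derivatives are $O(K^{-M})$ for $|y|\le K^2$. Thus $|p(t)|\le2\vartheta$ and $|X(t)-x|\le\vartheta$.
- On $[T,t_*]$, Lemma 5 applies. It gives $|X-z_k|\lesssim Kr$ and $|p|\lesssim\eta$.
- After $t_*$, as long as the speed is at most $\kappa^2$, each pulse is evaluated where $\theta\ge K^4$ and $|y|\le\theta/2$. The pump is again $O(K^{-M})$, and $|p|\lesssim\eta+K_1^{-N+b}\ll\kappa^2$.

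The characteristics therefore remain strictly inside the tube up to time $1$. Since $|\mathcal P_k|\lesssim\eta/r$ and $|\nabla_{t,x}\mathcal P_k|\lesssim\eta/r^2$, every pair $X^\pm$ with a common initial point satisfies (A1).

### Step 2. Reception of the signal

For such a pair, put $\Delta=|\delta X|+|\delta p|$ and $\Phi^\pm=\mathcal L(H^\pm(t,X^\pm),\dot X^\pm)$. Since $\varepsilon^{-2/3}\le K^{5N/6}$,

$$
K^{-N+b}h^{1/3}\le K^{-N/7}(\varepsilon+h)\qquad(h\ge0).\tag{6.1}
$$

On $\Omega_k\cap\{t\le2T\}$, we have $\delta H=\sum_{j\ge k}\delta\mathcal F_j$ by (5.3). Apart from the signal $j=k+1$, there are three contributions to $\delta\Phi$.

- The terms $j\ge k+2$ total at most $K_{k+1}^{-q(N-b)}\le\varepsilon$.
- By (A2) and Lemma 3, the term $j=k$ is at most $K^{-N+b}(K^i\varepsilon)^{1/3}$ for $t\le T+i\tau$.
- By (5.4), evaluating the force of $H^+$ on the two different characteristics costs at most $K^{-N+b}\Delta^{1/3}$.

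Using (6.1), we obtain for $t\le T+i\tau$

$$
\delta\Phi=\mathcal L\big(\mathcal S(t,X^-),\dot X^-\big)+O\big(\varepsilon+K^{-N/7}(K^i\varepsilon+\Delta)\big).\tag{6.2}
$$

On $[0,T]$, the pump adds only $O(K^{-M}\Delta)$ to $\delta\dot p$. Lemma 6(a) and Gronwall's inequality give $\Delta\lesssim K^{8m}\varepsilon$. Using Lemma 6(a) again, with $|X^--x|\le\vartheta$ and $|p^\pm|\le2\vartheta$,

$$\delta\dot p=\mathcal S_E(t,x)+O(\varepsilon),\qquad\delta\dot X=\delta p+O(\vartheta^2\Delta).$$

Consequently $\delta X(T)=I(T)+o(\varepsilon)$ and $|\delta p(T)|\lesssim\varepsilon/T$. In the variables of Section 4, Lemma 6(c) and (5.1) give

$$\delta\psi_0\asymp D_0\asymp\varepsilon/r=K^{-n-1}.\tag{6.3}$$

### Step 3. Amplification

Call an initial point *good* if $\cos\psi_i^+\ge1/2$ for $0\le i<n$. We claim that for good points

$$\delta\psi_i\asymp D_i\asymp K^{i-n-1}\qquad(0\le i\le n).\tag{6.4}$$

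Assume this for some $i<n$. Note that $\tau\eta^{-2}\varepsilon T^{-2}=K^{-2}\varepsilon/r$. Thus (6.2) and Lemma 6(b) give

$$g_i\lesssim K^{-2}\Big(D_i+\sup_{[i,i+1]}D\Big).$$

By (4.4), $g_i\lesssim D_i/K$. Since $D_i\lesssim K^{-2}$, (4.3) shows that both $\delta y_{i+1}$ and $\delta Q_{i+1}$ equal

$$K\cos\psi_i^+\,\delta\psi_i\,\big(e_1+O(K^{-1})\big).$$

This proves (6.4).

On $[T,t_*]$ we have $|\delta X|+|\delta\dot X|\lesssim\eta D$, and $\eta/r=K^{m+2}$. So (4.4), (6.4) and Step 2 give (A2).

At the end of the pulse train,

$$\delta\dot X(t_*)=u_0\big(e_1+O(K^{-1})\big),\qquad u_0\asymp\eta^2/K=w.$$

By (5.4), the accelerations on $[t_*,2T_{k-1}]$ are $O(K^{-(N-b)/q})$, which is at most $w/K^2$. Finally, (4.4) and Step 2 give

$$\int_0^{t_*}|\delta\dot X|\lesssim K^{8m}\varepsilon+r/K\ll wT .$$

Hence (A3) holds. We have shown that **every good initial point gives a pair in $\Gamma_k$, with $u\asymp w$.**

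### Step 4. There are many good points

Now compare two characteristics of the same field $F^+$, starting in $\mathcal Z_k$ at distance $h$. By (5.4) and (6.1), $\Delta\lesssim h+\varepsilon$ on $[0,T]$. On each later step, $g_i\lesssim K^{-2}(\varepsilon/r+\sup D)$. Thus (4.4) yields

$$D_i\lesssim K^i(h+\varepsilon)/r=K^ih/r+K^{i-n-1}.\tag{6.5}$$

Define the continuous function

$$
\Theta(x,p)=\chi\Big(\frac{x-z_k}r\Big)\chi\Big(\frac p\vartheta\Big)\prod_{i=0}^{n-1}\big(\cos\psi_i^+(x,p)-\tfrac35\big)_+ .
$$

We claim that

$$\int\Theta\gtrsim r^3\vartheta^3.\tag{6.6}$$

Fix $|p|\le\vartheta/4$ and $|x_2|,|x_3|\le r/10$, and let $x_1$ range over $|x_1-\kappa T|\le r/10$. Call the intervals $2\pi l+[-\frac1{20},\frac1{20}]$, $l\in\mathbb Z$, *cells*. We show by induction on $i<n$ that there are $\gtrsim K^i$ intervals of values of $x_1$, with disjoint interiors, on each of which:

- each of $\psi_0^+,\dots,\psi_i^+$ stays in a single cell;
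- $\psi_i^+$ covers its cell.

For $i=0$ this follows from $\psi_0^+=(x_1-\kappa T)/r+o(1)$. By (4.2), with $\psi_{-1}^+:=\psi_0^+$,

$$\psi_{i+1}^+=K\sin\psi_i^++2\psi_i^+-\psi_{i-1}^++O(1).$$

So on each interval of level $i$, the continuous function $\psi_{i+1}^+$ has oscillation $\gtrsim K$. The interval therefore contains $\gtrsim K$ intervals of level $i+1$.

By (6.5), each interval of level $n-1$ has length $\gtrsim rK^{1-n}$. On these intervals $\Theta\gtrsim1$. Fubini's theorem gives (6.6).

### Step 5. The fixed point

Let $\widetilde\Theta$ be the convolution of $\Theta$ with a standard nonnegative mollifier of radius $\varepsilon\ll\vartheta$. Its support lies in the interior of $\mathcal Z_k$. By (6.5), moving an initial point by $\varepsilon$ changes each $\psi_i^+$, $i<n$, by $O(K^{-2})$. So the support consists of good points. Put

$$f_{0,k}=a_k\widetilde\Theta,\qquad a_k=\varepsilon_k\Big/\int u\,\widetilde\Theta\,dx\,dp .$$

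By Step 3 and (6.6),

$$
a_k\lesssim\frac{\varepsilon_k}{wr^3\vartheta^3}=K^{98m+7}\varepsilon_k,\qquad
\|f_{0,k}\|_{C^\alpha}\lesssim K^{98m+7-N(1-q\alpha)}\le K^{-1}.\tag{6.7}
$$

Let $\pi_k'$ be the image of $f_{0,k}\,dx\,dp$ under $(x,p)\mapsto(X^+,X^-)$. It is supported in $\Gamma_k$, and $\int u\,d\pi_k'=\varepsilon_k$. The flows preserve volume and the momenta are at most $1$, so the spatial densities are $O(a_k)$. Thus $\pi_k'\in\mathcal M_k$.

The map $\pi\mapsto\pi'$ is continuous on the compact metrizable space $\mathcal M$. Indeed, take a convergent sequence in $\mathcal M$.

- The kernel $F[X](t,x)$ is continuous in $X\in C^2$ away from $X(t)=x$. The contribution of $|X(t)-x|\le h$ tends to zero with $h$, uniformly by (5.2). So each $\mathcal F_j^\pm$ converges pointwise, and locally uniformly by Lemma 3.
- The correctors $\mathcal C_j$ converge too, by the uniform $C^{10}$ bounds. The summable bounds of Section 5 then give uniform convergence of $F^\pm$ on each $\Omega_k$.
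- Osgood's lemma gives convergence of the characteristics, uniformly on $\mathcal Z_k$. The equations of motion upgrade this to $C^2$. Hence $\Theta$, $a_k$ and $\pi_k'$ converge.

By the Schauder–Tychonoff theorem, there is a fixed point $\pi=\pi'$.

### Step 6. Conclusion

At the fixed point, let $f_k^\pm$ be the transport of $f_{0,k}$ by $F^\pm$. Set $f^\pm=\sum_kf_k^\pm$ and $f_0=\sum_kf_{0,k}$. By (6.7), these series converge uniformly with a common compact support, and $\|f_0\|_{C^\alpha}\to0$ as $K_1\to\infty$.

Each $f_k^\pm$ is continuous and solves the Vlasov equation with field $F^\pm$. Hence so does $f^\pm$. Because $\pi=\pi'$, the sources of $\mathcal F_k^\pm$ are exactly the charge and current of $f_k^\pm$. The pumps and correctors are vacuum solutions. Therefore $(f^\pm,F^\pm)$ are weak solutions with the same initial data.

The supports of the $f_{0,k}$ are disjoint. They remain disjoint under each flow, because characteristics are unique in each tube. Thus all $L^p$ norms are conserved.

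Since $j^\pm\in L^\infty_tL^2_x$, the linear Maxwell equations give $\frac d{dt}\frac12\int|F^\pm|^2=-\int E^\pm\cdot j^\pm$. Testing the Vlasov equation with the kinetic energy gives the opposite term. So the energy is conserved.

Suppose $f^+=f^-$ on $[0,t]$. Then $F^+=F^-$ there, so $X^+=X^-$ on $[0,2T_k]$ for large $k$. This contradicts $u>0$.

The existence theorem of [DL, R], applied at time $1$, continues both solutions globally. The estimates used only that $v$ is smooth with $v(p)=p+O(|p|^3)$, so the proof also applies to $v(p)=p$. ∎

## 7. Proof of Theorem 2

Let $(f^\pm,F^\pm)$ be two compactly supported weak solutions with the same data. Their speeds are at most some $v_*<1$, and their spatial densities are bounded. Constants may depend on the two solutions.

For a Borel function $h$ and a time interval $J$, define

$$\|h\|_J=\sup_X\Big(\int_J|h(t,X(t))|^2dt\Big)^{1/2},$$

where the supremum is over all paths of speed at most $v_*$.

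**Coupling and representation.** The superposition principle [AGS, Theorem 8.2.1] states that a nonnegative solution of a continuity equation, whose vector field is square integrable against it, is represented by a measure on integral curves. Apply it to $f^\pm$, and glue the two measures along their common initial point. This gives a coupling $\pi$.

Extend the paths to $t<0$ by uniform motion. Since $F^\pm\in L^2_{t,x}$, we have $\iint|\ddot Y^\pm|^2dt\,d\pi<\infty$. By uniqueness for the linear Maxwell equations,

$$F^\pm=F^{\rm vac}+\int F[Y^\pm]\,d\pi\quad\text{a.e.},$$

with a common vacuum field $F^{\rm vac}$. Its datum is in $H^1$, because the fields of uniformly moving charges have Fourier transforms $O(|\xi|^{-1})$ and $f_0$ is bounded with compact support. Polar coordinates in frequency and Plancherel's theorem give

$$F^{\rm vac}(t,x)=\int_{S^2}F_\omega(t-\omega\cdot x)\,d\omega,\qquad\int_{S^2}\|F_\omega\|_{L^2(\mathbb R)}^2d\omega<\infty .$$

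Let $\mathsf M$ be the one-dimensional maximal operator, and let $s^\pm(t,x)$ be the retarded times of $Y^\pm$. Put

$$
g(t,x)=1+\int\mathsf MF_\omega(t-\omega\cdot x)\,d\omega+\sum_\pm\Big(\int\big(\mathsf M\ddot Y^\pm\big)^2(s^\pm(t,x))\,d\pi\Big)^{1/2}.
$$

Along any path of speed at most $v_*$, both the phase $t-\omega\cdot X(t)$ and the retarded times are bi-Lipschitz functions of $t$. Hence $\|g\|_{[0,\bar T]}\lesssim1$. Since $\int R^{-2}d\pi\lesssim1$, Cauchy–Schwarz in (2.2) gives $|F^\pm|\lesssim g$. Thus almost every characteristic satisfies $|\ddot X^\pm|\lesssim g(t,X^\pm)$, and the accelerations are uniformly bounded in $L^2_t$.

For $h\ge0$, $l\in\{1,2\}$ and a characteristic $X$, the density bound gives

$$
\int\!\!\int_J\frac{h(s,Y^\pm(s))^l}{|X(s)-Y^\pm(s)|^2}\,ds\,d\pi
\lesssim\int_{|y|\le C}\int_J\frac{h(s,X(s)+y)^l}{|y|^2}\,ds\,dy\lesssim\|h\|_J^l.\tag{7.1}
$$

**The distance.** Suppose the coupled paths agree up to $t_0$, and let $J=[t_0,t_1]$ be short. Put

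$$U(t)=\operatorname*{ess\,sup}_\pi\sup_{s\le t}|\delta X(s)|,\qquad\bar U=U(t_1).$$

We may assume $\bar U>0$. Let $D$ be the infimum of $\|h\|_J$ over all $h\ge0$ such that

$$|\delta p(t)|\le h(t,X^+(t))+h(t,X^-(t))\qquad dt\otimes\pi\text{-a.e. on }J.$$

Then $D<\infty$, $\|\delta\dot X\|_{L^2(J)}\lesssim D$ and $\bar U\lesssim|J|^{1/2}D$. The function

$$d(t,x)=\sum_\pm\Big(\int|\delta\dot Y(s^\pm(t,x))|^2d\pi\Big)^{1/2}$$

satisfies $\|d\|_J\lesssim D$. We will prove that, for $t\in J$,

$$
|\delta p(t)|\lesssim D+\int_J\ell(U)+\sum_\pm\big(\bar Ug+|J|^{1/2}d\big)(t,X^\pm(t)).\tag{7.2}
$$

The constant function $1$ has norm $|J|^{1/2}$. So (7.2) gives $D\lesssim|J|^{1/2}D+\int_J\ell(U)$, and hence $U(t_1)\lesssim\int_{t_0}^{t_1}\ell(U)$ for short $J$. Osgood's lemma gives $U=0$ there. Iteration proves the theorem.

To prove (7.2), fix a pair $X^\pm$ and put $e=|\delta\dot X|+\bar U\,\mathsf M\ddot X^-$. Then $\|e\|_{L^2(J)}\lesssim D$. Whenever $t^\pm\in J$ and $|t^+-t^-|\lesssim\bar U$,

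$$|\dot X^+(t^+)-\dot X^-(t^-)|\lesssim e(t^+).\tag{7.3}$$

**The vacuum field.** Parametrize the impulse from one plane wave by the shifted variable $\zeta=t-\omega\cdot X(t)$. It becomes $\int c(\omega,\dot X)F_\omega(\zeta)\,d\zeta$, with $c$ smooth. The rough factor $F_\omega(\zeta)$ is now the same for both paths.

The times at which the two paths reach a given phase differ by $O(\bar U)$, and so do the upper limits of integration. By (7.3), the impulses differ by at most a constant times

$$D\|F_\omega\|_{L^2}+\bar U\,\mathsf MF_\omega(t-\omega\cdot X^+(t)).$$

Its integral over $\omega$ is bounded by the right side of (7.2).

**The retarded field.** Parametrize the impulse from $Y^\pm$ by the emission time $s$. Let $t^\pm(s)$ be the reception time, so that

$$R^\pm=t^\pm(s)-s\asymp|X^\pm(s)-Y^\pm(s)|.$$

Since $dt/ds=(1-\nu\cdot\dot Y)/(1-\nu\cdot\dot X)$, the impulse has the form

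$$\int\big(\tilde c_0R^{-2}+\tilde c_1\ddot YR^{-1}\big)ds,$$

with $\tilde c_0,\tilde c_1$ smooth in $(\nu,\dot X,\dot Y)$. The lower limits agree, and the upper limits differ by $O(\bar U)$.

Absorb into $\tilde c_0,\tilde c_1$ a smooth cutoff that vanishes for $R\le C_0\bar U$ and equals $1$ for $R\ge2C_0\bar U$, where $C_0$ is large. By the density bound and (7.1), the discarded part has $\pi$-integral $O(\bar U)$. Wherever either cutoff is nonzero, $R^+\asymp R^-=:R$. Also $|t^+-t^-|\lesssim U(t^+)$.

On the common range of $s$, write

$$\delta(\tilde c_1\ddot Y/R)=\delta(\tilde c_1/R)\,\ddot Y^++(\tilde c_1/R)^-\,\delta\ddot Y,$$

and integrate the last term by parts. By (7.3), all the resulting integrands, including $\delta(\tilde c_0/R^2)$, are bounded by a constant times

$$
\frac{U(t^+)}{R^3}+\frac{e(t^+)+|\delta\dot Y|+\bar U|\ddot Y^+|}{R^2}
+\big(e(t^+)+|\delta\dot Y|\big)\frac{|\ddot Y^+|+|\ddot Y^-|+|\ddot X^-(t^-)|}{R}.
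$$

Integrate in $s$ and $\pi$. For terms depending only on the reception time, use that time as the variable and apply the density bound.

- The first term gives at most $C(1+\log_+(1/\bar U))\int_JU\lesssim\int_J\ell(U)$.
- The second gives $O(D)$, by (7.1) and the definition of $D$.
- In the third, the first factor has $L^2(ds\,d\pi)$ norm $O(D)$. The second factor has norm $O(1)$, by (7.1) and the density bound.

It remains to treat the endpoints. The lower boundary term vanishes. The upper one is $O(|\delta\dot Y|/R)$, evaluated at the smaller of the times $s^\pm(t,X^\pm(t))$. It vanishes unless that time exceeds $t_0$, which forces $R\lesssim|J|$. Since $\int_{R\lesssim|J|}R^{-2}d\pi\lesssim|J|$, its $\pi$-integral is at most $C|J|^{1/2}\sum_\pm d(t,X^\pm(t))$.

Finally, the interval between the two upper limits contributes $O(\bar U(R^{-2}+R^{-1}\mathsf M\ddot Y))$, evaluated at the larger limit. Its $\pi$-integral is at most $C\bar U\sum_\pm g(t,X^\pm(t))$. This proves (7.2). ∎
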